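\documentclass[a4paper,10pt]{amsart}

\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[ruled,vlined,algo2e]{algorithm2e}
\usepackage{hyperref}

\def\cH{\mathcal{H}}
\def\pmc{{\sc Pmc-Enum}}
\DeclareMathOperator{\cc}{cc}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\parent}{parent}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\title[The \pmc\ Problem]{On the Enumeration of Potential Maximal Cliques with Polynomial Delay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A potential maximal clique of a graph is a set of vertices that forms a maximal clique in at least one of its minimal triangulations. This paper deals with the problem of listing these sets, which we call the \pmc\ problem. The algorithm given by Bouchitt\'e and Todinca in 2002 is quadratic in the number of solutions, and it has remained open whether a linear dependence is possible. Firstly we show that, apart from a few extra sets, the potential maximal cliques are the minimal transversals of a hypergraph defined by connected domination. Secondly, we use this description to obtain a generation rule which builds each solution from a single known set, where the classical rule needs a pair of minimal separators. Finally, we give an algorithm for the \pmc\ problem in arbitrary graphs with polynomial delay and linear space. It follows that the treewidth and the minimum fill-in of any graph can be computed in time linear in its number of potential maximal cliques, up to a factor polynomial in its number of vertices.
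\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The \textsc{Treewidth} and \textsc{Minimum Fill-in} problems are two central NP-hard graph problems. Each asks for a best chordal supergraph of a given graph, measured by its clique number or by its number of edges. Bouchitt\'e and Todinca \cite{BT01} solved both by dynamic programming over the \emph{potential maximal cliques}, that is, the maximal cliques of the minimal triangulations. The same scheme solves \textsc{Maximum Independent Set}, \textsc{Feedback Vertex Set} and many other problems \cite{FV10,FTV15}, and it underlies practical treewidth solvers \cite{Tamaki19}. Up to a polynomial factor, the dynamic programming is linear in the number of potential maximal cliques. The bottleneck is to list them, and this task (the \pmc\ problem) is our subject.

A graph may have exponentially many potential maximal cliques, so a listing algorithm has to be judged against the size of its output. It runs in \emph{output-polynomial time} if its total time is polynomial in the input and output sizes. It has \emph{polynomial delay} if it spends only a time polynomial in the input size on each next solution \cite{JYP88}. The second requirement is stronger, and makes the total time linear in the number of solutions.

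The \pmc\ problem is tied to the enumeration of minimal separators, which is well understood \cite{KK98,BBC00,Takata10}. Let $G$ have $n$ vertices and $m$ edges, and let $\Pi(G)$ and $\Delta(G)$ be its sets of potential maximal cliques and of minimal separators. Bouchitt\'e and Todinca \cite{BT02} list $\Pi(G)$ in time $O(n^2m|\Delta(G)|^2)$ by examining pairs of minimal separators. As $|\Delta(G)|\leq n|\Pi(G)|$, this is quadratic in $|\Pi(G)|$. The question whether time $|\Pi(G)|\,n^{O(1)}$ can be reached goes back to their work. It is in the list of open problems of IWPEC 2006 \cite{IWPEC06} and was raised again in \cite{BCLPR24,GKTZ25}. Brosse, Conte, Limouzy, Punzi and Rucci \cite{BCLPR24} reduced the space to a polynomial, at the cost of a larger output-polynomial running time. Grigoriev, Kobayashi, Tamaki and van der Zanden \cite{GKTZ25} obtained polynomial delay in triconnected planar graphs. Recently Kenig \cite{Kenig26} considered the related problem of listing only the solutions whose size is bounded by a parameter $k$, and achieved delay $2^{O(k^3)}n^4\log n$. In terms of $n$ alone, Fomin and Villanger \cite{FV10} list $\Pi(G)$ in time $O(1.7347^n)$.

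We answer the question positively for all graphs. Our starting point is an idea of Kant\'e, Limouzy, Mary and Nourine \cite{KLMN14}. They compared the minimal transversals of a hypergraph with the minimal dominating sets of an associated graph, and used private neighbours to show that the two families differ only by a few extra sets, each given by a pair of vertices. They also related connected domination to separators by transversality. We first make a comparison of the same kind for potential maximal cliques. We associate with $G$ a hypergraph whose transversals are the sets that no connected set dominates from outside, and we prove that each of its minimal transversals is a potential maximal clique or a minimal separator plus a pair of vertices. We do not hand this hypergraph to a general algorithm for minimal transversals: it may have exponential size, and under the Exponential Time Hypothesis no such algorithm is output-polynomial \cite{KKW26}. Its role is to let us build solutions by greedy deletion while keeping a prescribed set of vertices.

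We then derive a generation rule. As in \cite{BT02}, the vertices of $G$ are inserted one at a time. We show that each solution created by an insertion is determined by two vertices and one other set. This set is a minimal separator, or a potential maximal clique for which the inserted vertex lies in a smaller component. The loop over pairs of separators thus disappears, and the total time becomes $|\Pi(G)|\,n^{O(1)}$.

We finally arrange the solutions in a tree that can be explored without storing them. For connected graphs this solves the \pmc\ problem with delay $O(n^6m)$ and space $O(n+m)$, and other graphs are treated one component at a time.

\medskip

\paragraph{\bf Paper Organisation.} Section \ref{sec:prelim} fixes the notation. The comparison with minimal transversals is made in Section \ref{sec:trans}, and the generation rule is proved in Section \ref{sec:gen}. Section \ref{sec:delay} contains the polynomial delay algorithm. Consequences for treewidth and other optimisation problems are drawn in Section \ref{sec:appl}.

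\section{Preliminaries}\label{sec:prelim}

Graphs are finite, simple and undirected, and have at least one vertex. For $X\subseteq V(G)$, we write $G[X]$ for the subgraph induced by $X$ and $G\setminus X$ for the one induced by $V(G)\setminus X$. We write $N_G(X)$ for the set of vertices outside $X$ with a neighbour in $X$, and put $N_G[X]:=X\cup N_G(X)$ and $N_G(x):=N_G(\{x\})$. The subscript is dropped when the graph is clear. A set $C$ is \emph{connected} if it is non-empty and $G[C]$ is connected, and components are viewed as sets of vertices. We say that $C$ \emph{dominates} $X$ if $X\subseteq N(C)$. Note that $C$ and $X$ are then disjoint. A component of $G\setminus X$ that dominates $X$ is a \emph{full component} of $X$.

For $X\subseteq V(G)$ and $u\in V(G)$, we let $\cc_G(X,u)$ be the component of $G\setminus (X\setminus\{u\})$ that contains $u$. If $u\notin X$, this is a component of $G\setminus X$. If $u\in X$, it consists of $u$ and of the components of $G\setminus X$ in which $u$ has a neighbour. Two distinct vertices are \emph{$X$-linked} if they are joined by a path, possibly a single edge, with no internal vertex in $X$. They are then $X'$-linked for each $X'\subseteq X$. The next two facts are immediate from the definitions.

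\begin{lem}\label{lem:cc}
Let $G$ be a graph and $X\subseteq V(G)$.
\begin{enumerate}
\item[(i)] Two distinct vertices $u,w\in X$ are $X$-linked if and only if $w\in N(\cc(X,u))$.
\item[(ii)] If $C$ is connected, $t\in C$, $N(C)\subseteq X$ and $X\cap C\subseteq\{t\}$, then $\cc(X,t)=C$.
\end{enumerate}
\end{lem}

A set $S$ is an \emph{$xy$-separator} if $x$ and $y$ lie in distinct components of $G\setminus S$. It is inclusion-wise minimal with this property exactly when both components are full. A \emph{minimal separator} is a minimal $xy$-separator for some $x$ and $y$, or equivalently a set with at least two full components. (This is the classical notion. In \cite{KLMN14} the name is kept for those that contain no other separator.) The empty set is a minimal separator of a disconnected graph. The set of minimal separators of $G$ is denoted by $\Delta(G)$. A \emph{block} is a full component of a minimal separator.

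A graph is \emph{chordal} if all its induced cycles are triangles. A \emph{minimal triangulation} of $G$ is a chordal graph obtained by adding to $G$ an inclusion-wise minimal set of edges. A \emph{potential maximal clique} of $G$ is a maximal clique of some minimal triangulation of $G$, and $\Pi(G)$ is the set of all of them. We use them only through the following characterisation.

\begin{prop}[{\cite[Theorem 3.15]{BT01}}]\label{prop:BT}
A set $\Omega\subseteq V(G)$ belongs to $\Pi(G)$ if and only if it has no full component and its vertices are pairwise $\Omega$-linked.
\end{prop}

The set $\Pi(G)$ is the disjoint union of the sets $\Pi(G[C])$ over the components $C$ of $G$, and Proposition \ref{prop:BT} holds whether or not $G$ is connected.

The \pmc\ problem takes a graph $G$ and asks for each element of $\Pi(G)$ exactly once. The \emph{delay} of an algorithm is the longest time spent before the first output, between two consecutive outputs, or after the last one. By the previous paragraph we may assume that the input graph is connected, with $n\geq 2$ vertices and $m\geq n-1$ edges. Our lemmas are valid for all graphs, and their running times refer to induced subgraphs of the input graph. In such a subgraph, the components left by a set $X$ and their neighbourhoods are found in time $O(m)$. Hence time $O(nm)$ suffices to test whether $X$ is a potential maximal clique (by Lemma \ref{lem:cc}(i) and Proposition \ref{prop:BT}), or to reduce an $xy$-separator to a minimal one. Space is counted in words of $O(\log n)$ bits.

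A \emph{hypergraph} $\cH$ is a family of non-empty subsets, called \emph{hyperedges}, of a finite ground set. A \emph{transversal} is a subset of the ground set that meets all hyperedges, and $tr(\cH)$ is the set of inclusion-wise minimal transversals.

\section{Potential Maximal Cliques are Minimal Transversals}\label{sec:trans}

The absence of a full component is preserved when vertices are added to a set. It can therefore be expressed by a hypergraph.

\begin{defn}\label{defn:H}
We associate with a graph $G$ the hypergraph $\cH(G)$ on $V(G)$ whose hyperedges are the sets $V(G)\setminus N(C)$, where $C$ ranges over the connected sets of $G$.
\end{defn}

\begin{lem}\label{lem:trans}
A set $X\subseteq V(G)$ is a transversal of $\cH(G)$ if and only if no connected set dominates $X$, if and only if $X$ has no full component.
\end{lem}

\begin{proof}
The set $X$ misses $V(G)\setminus N(C)$ exactly when $C$ dominates $X$. A connected set that dominates $X$ lies in a component of $G\setminus X$, and this component is full. Conversely, a full component is a connected set that dominates $X$.
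\end{proof}

In a minimal dominating set, each vertex is justified by a private neighbour. The next lemma gives the corresponding certificate for $\cH(G)$.

\begin{lem}\label{lem:certificate}
Let $X$ be a transversal of $\cH(G)$ and $u\in X$. Then $X\setminus\{u\}$ is not a transversal if and only if $u$ is $X$-linked to all other vertices of $X$, or $X\setminus\{u\}=N(F)$ for some component $F$ of $G\setminus X$.
\end{lem}

\begin{proof}
The components of $G\setminus(X\setminus\{u\})$ are $\cc(X,u)$ and the components $F$ of $G\setminus X$ with $u\notin N(F)$. By Lemma \ref{lem:cc}(i), the first condition says that $\cc(X,u)$ is a full component of $X\setminus\{u\}$. The second says that one of the others is. We conclude with Lemma \ref{lem:trans}.
\end{proof}

We can now describe all minimal transversals. The first assertion below restates the known fact that each proper subset of a potential maximal clique has a full component (see \cite{BT01,GKTZ25}). The second is the counterpart of the description of the minimal dominating sets of co-bipartite incidence graphs in \cite[Section 3]{KLMN14}.

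\begin{thm}\label{thm:trans}
For every graph $G$ we have $\Pi(G)\subseteq tr(\cH(G))$. Moreover, each $X\in tr(\cH(G))\setminus\Pi(G)$ contains two distinct vertices $x$ and $y$ that are not $X$-linked, and for any two such vertices $X\setminus\{x,y\}\in\Delta(G)$.
\end{thm}

\begin{proof}
Let $\Omega\in\Pi(G)$. By Proposition \ref{prop:BT} and Lemma \ref{lem:trans} it is a transversal. Its vertices are pairwise $\Omega$-linked, so it is minimal by Lemma \ref{lem:certificate}.

Now let $X\in tr(\cH(G))\setminus\Pi(G)$. As $X$ has no full component, Proposition \ref{prop:BT} gives distinct $x,y\in X$ that are not $X$-linked. Take any such pair and put $S:=X\setminus\{x,y\}$. By Lemma \ref{lem:certificate}, there are components $F_x$ and $F_y$ of $G\setminus X$ with $N(F_x)=S\cup\{x\}$ and $N(F_y)=S\cup\{y\}$. The sets $F_x\cup\{x\}$ and $F_y\cup\{y\}$ are connected and dominate $S$, so $x$ and $y$ lie in full components of $S$. These components are distinct, because a path from $x$ to $y$ in $G\setminus S$ would have no internal vertex in $X$.
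\end{proof}

\begin{rem}
The extra sets do occur: take the first, third and fifth vertices of a path on five vertices. By Theorem \ref{thm:trans}, there are at most $n^2|\Delta(G)|$ of them.
\end{rem}

Greedy deletion from a transversal therefore always leads to a potential maximal clique or to a minimal separator. If the deletions are made in two rounds, we can also protect a prescribed set of vertices.

\begin{prop}\label{prop:sandwich}
Let $M\subseteq X\subseteq V(G)$. Assume that
\begin{enumerate}
\item[(a)] the vertices of $M$ are pairwise $X$-linked, and
\item[(b)] no component of $G\setminus X$ dominates $M$.
\end{enumerate}
Then one can compute in time $O(nm)$ a set $Y\in\Pi(G)\cup\Delta(G)$ with $M\subseteq Y\subseteq X$.
\end{prop}

\begin{proof}
Let $X_1$ be inclusion-wise minimal such that $M\subseteq X_1\subseteq X$ and no component of $G\setminus X_1$ dominates $M$. Let $z\in X_1\setminus M$. By minimality, some component of $G\setminus(X_1\setminus\{z\})$ dominates $M$. It is not a component of $G\setminus X_1$, so it is $\cc(X_1,z)$. Hence $z$ is $X_1$-linked to each vertex of $M$. Together with (a), this shows that
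\begin{equation}\label{eq:linked}
\text{each $u\in M$ is $X_1$-linked to all other vertices of $X_1$.}
\end{equation}

A full component of $X_1$ would dominate $M$, so $X_1$ is a transversal of $\cH(G)$. Let $X_2\subseteq X_1$ be a minimal transversal. For $u\in M$, the set $X_1\setminus\{u\}$ is not a transversal, by \eqref{eq:linked} and Lemma \ref{lem:certificate}. Thus $M\subseteq X_2$. If $X_2\in\Pi(G)$, we take $Y:=X_2$. Otherwise Theorem \ref{thm:trans} gives $x,y\in X_2$ that are not $X_2$-linked and such that $Y:=X_2\setminus\{x,y\}$ is in $\Delta(G)$. These two vertices are not $X_1$-linked either. By \eqref{eq:linked} neither of them is in $M$, and so $M\subseteq Y$.

The properties defining $X_1$ and $X_2$ are preserved by taking supersets within $X$. Each of the two sets is therefore found by trying once to delete each vertex, at cost $O(m)$ per attempt. Testing $X_2$ and finding $x$ and $y$ takes time $O(nm)$.
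\end{proof}

\section{Adding a Vertex}\label{sec:gen}

In this section we follow the scheme of \cite{BT02} and compare $\Pi(G)$ with $\Pi(G\setminus\{a\})$ for a vertex $a$. We begin with two known facts (see \cite{BT02,BCLPR24}), which say that nothing is lost when vertices are added. We include their proofs because the algorithm uses the constructions.

\begin{lem}\label{lem:lift}
Let $a\in V(G)$ and $Q\in\Pi(G\setminus\{a\})$. Then exactly one of $Q$ and $Q\cup\{a\}$ belongs to $\Pi(G)$, and it can be found in time $O(m)$.
\end{lem}

\begin{proof}
The vertices of $Q$ are pairwise $(Q\cup\{a\})$-linked in $G$, and no component of $G\setminus(Q\cup\{a\})$ dominates $Q$. If $\cc_G(Q,a)$ does not dominate $Q$, then $Q$ has no full component in $G$, and $Q\in\Pi(G)$. Otherwise $a$ is $(Q\cup\{a\})$-linked to each vertex of $Q$, and $Q\cup\{a\}\in\Pi(G)$. The two sets cannot both be minimal transversals of $\cH(G)$, so Theorem \ref{thm:trans} gives uniqueness.
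\end{proof}

\begin{lem}\label{lem:liftsep}
Let $U\subseteq V(G)$ and $Y\in\Delta(G[U])$. Then one can compute in time $O(nm)$ a set $S\in\Delta(G)$ with $S\cap U=Y$.
\end{lem}

\begin{proof}
Choose $x$ and $y$ in distinct full components of $Y$ in $G[U]$. The set $Y\cup(V(G)\setminus U)$ is an $xy$-separator of $G$, and we reduce it to a minimal one, $S$. Then $S\cap U$ is an $xy$-separator of $G[U]$ contained in $Y$, so it is equal to $Y$.
\end{proof}

A potential maximal clique $\Omega$ is determined by any of its vertices $t$ together with $\cc(\Omega,t)$, a representation also used in \cite{FV10}. It allows us to recover $\Omega$ from a superset, provided that the surplus lies in one component.

\begin{defn}\label{defn:ext}
For $Y\subseteq V(G)$ and $v,t\in V(G)$, we let
\[
\ext_G(Y,v,t):=\{t\}\cup N_G\bigl(\cc_G(Y\cup N_G(v),t)\bigr).
\]
\end{defn}

\begin{lem}\label{lem:recover}
Let $\Omega\in\Pi(G)$ and let $K$ be a component of $G\setminus\Omega$. Then $\Omega\setminus N(K)\neq\emptyset$ and $K$ is a block. Moreover, if $t\in\Omega\setminus N(K)$, $v\in K$ and $\Omega\setminus N(v)\subseteq Y\subseteq\Omega\cup K$, then $\ext_G(Y,v,t)=\Omega$.
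\end{lem}

\begin{proof}
As $K$ is not a full component of $\Omega$, the set $\Omega\setminus N(K)$ is not empty. Let $t$ be any of its vertices and put $C:=\cc(\Omega,t)$. We have $C\cap(\Omega\cup K)=\{t\}$, because $t$ has no neighbour in $K$. By Proposition \ref{prop:BT} and Lemma \ref{lem:cc}(i), $N(C)=\Omega\setminus\{t\}$. So $C$ dominates $N(K)$ and lies in a full component of $N(K)$ other than $K$. Hence $K$ is a block.

Now put $X:=Y\cup N(v)$. Since $N(v)\subseteq\Omega\cup K$, we have $\Omega\subseteq X\subseteq\Omega\cup K$. Lemma \ref{lem:cc}(ii) gives $\cc(X,t)=C$, and so $\ext_G(Y,v,t)=\{t\}\cup N(C)=\Omega$.
\end{proof}

It remains to find a suitable set $Y$ that is simpler than $\Omega$. Given $\Omega\in\Pi(G)$ and a component $K$ of $G\setminus\Omega$, we call two distinct vertices of $\Omega$ \emph{partners} if they are not $(\Omega\cup K)$-linked. This is a variant of the active pairs of \cite{BT02}, and Case 1 below adapts their way of separating such a pair. The following lemma is the main step of the paper.

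\begin{lem}\label{lem:key}
Let $\Omega\in\Pi(G)$, let $K$ be a component of $G\setminus\Omega$ and let $a\in K$. Assume that some two vertices of $\Omega$ are partners. Then one can compute in time $O(nm)$ a vertex $v\in K$ and a set $Y$ with $\Omega\setminus N(v)\subseteq Y\subseteq\Omega\cup K$ such that either
\begin{enumerate}
\item[(i)] $Y\in\Delta(G)$, or
\item[(ii)] $Y\in\Pi(G)$, $a\notin Y$ and $\cc(Y,a)\subsetneq K$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $A\neq\emptyset$ be the set of vertices of $\Omega$ that have a partner. Two partners are $\Omega$-linked by Proposition \ref{prop:BT}. The interior of a path witnessing this must meet $K$, and hence lies in $K$. Therefore $A\subseteq N(K)$.

Order $K$ as $z_1,\ldots,z_k$ so that $z_1=a$ and each non-empty prefix is connected. Let $j$ be the least index such that $\{z_1,\ldots,z_j\}$ dominates $A$, and put
\[
v:=z_j,\qquad Z:=\{z_1,\ldots,z_{j-1}\},\qquad R:=A\setminus N(Z).
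\]
Thus $R$ is the set of private neighbours of $v$ in $A$ with respect to $Z\cup\{v\}$. By the choice of $j$ we have $\emptyset\neq R\subseteq N(v)$. So it is enough to find a set $Y$ with $\Omega\setminus R\subseteq Y\subseteq\Omega\cup K$ that satisfies (i) or (ii).

\medskip
\noindent\textbf{Case 1.}~ All partners of vertices of $R$ are in $R$. Choose partners $x,y\in R$. Then $X:=(\Omega\cup K)\setminus\{x,y\}$ is an $xy$-separator. Let $Y\subseteq X$ be a minimal $xy$-separator. A vertex $u\in\Omega\setminus R$ is a partner of neither $x$ nor $y$, so it is $(\Omega\cup K)$-linked to both. This gives a walk from $x$ to $y$ that meets $X$ only in $u$, and hence $u\in Y$. Thus $\Omega\setminus R\subseteq Y$ and (i) holds.

\medskip
\noindent\textbf{Case 2.}~ Some $r\in R$ has a partner $s\notin R$. Then $s\in A\setminus R\subseteq N(Z)$. In particular $Z$ is not empty, so it is connected and contains $a$. We exchange $r$ for its neighbours in $K$ and put
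\[
X:=(\Omega\setminus\{r\})\cup(N(r)\cap K).
\]
A vertex of $K\setminus X$ is not adjacent to $r$, so all its neighbours are in $K\cup X$. Hence each component of $G\setminus X$ is contained in $K$ or disjoint from $K$.

Since $r\notin N(Z)$, the set $Z$ is disjoint from $X$. Let $K'$ be the component of $G\setminus X$ that contains $Z$. Then $K'\subseteq K\setminus N(r)$, and $K'\neq K$ because $r\in N(K)$. As $K$ is connected, there is a vertex $w\in N(K')\cap K$. Put
\[
M:=(\Omega\setminus A)\cup N(K').
\]
We have $M\subseteq X$, because $r\in A$. We also have $\Omega\setminus R\subseteq M$, because $A\setminus R\subseteq N(Z)\cap\Omega\subseteq N(K')$. In particular $s\in M$. Let us check the two conditions of Proposition \ref{prop:sandwich}.

(a) Two vertices of $N(K')$ are $X$-linked through $K'$. Any other pair in $M$ consists of some $u\in\Omega\setminus A$ and some $u'\in X\setminus\{u\}$. The vertex $u$ has no partner, so it is $(\Omega\cup K)$-linked to all other vertices of $\Omega$. Since $X\subseteq\Omega\cup K$, this settles the case $u'\in\Omega$. Otherwise $u'\in N(r)\cap K$. Take a path from $u$ to $r$ with no internal vertex in $\Omega\cup K$, and extend it by the edge $ru'$. As $r\notin X$, the resulting path has no internal vertex in $X$.

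(b) Let $F$ be a component of $G\setminus X$. We exhibit a vertex of $M$ outside $N(F)$.
\begin{itemize}
\item If $F\subseteq K$, take $t\in\Omega\setminus N(K)$. Then $t\in\Omega\setminus A\subseteq M$ and $t\notin N(F)$.
\item If $r\in F$, then $F\cap(\Omega\cup K)=\{r\}$. As $r$ and $s$ are not $(\Omega\cup K)$-linked, $s\notin N(F)$.
\item Otherwise $F$ is disjoint from $\Omega\cup K$. It then has no neighbour in $K$, and $w\notin N(F)$.
\end{itemize}

Proposition \ref{prop:sandwich} now gives $Y\in\Pi(G)\cup\Delta(G)$ with $\Omega\setminus R\subseteq M\subseteq Y\subseteq X\subseteq\Omega\cup K$. This set contains $N(K')$ and is disjoint from $K'$. So $a\notin Y$, and $\cc(Y,a)=K'\subsetneq K$ by Lemma \ref{lem:cc}(ii). Hence (i) or (ii) holds.

\medskip
The partners of one vertex are found in time $O(m)$ by Lemma \ref{lem:cc}(i). So $A$, $v$, $R$ and the case that applies are determined in time $O(nm)$, and in both cases $Y$ is computed within the same bound.
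\end{proof}

We can now state the generation rule.

\begin{thm}\label{thm:gen}
Let $G$ be a graph with at least two vertices, let $a\in V(G)$, and let $\Omega\in\Pi(G)$ be such that $\Omega\setminus\{a\}\notin\Pi(G\setminus\{a\})$. Then one can compute in time $O(nm)$ a set $Y$ and two vertices $v$ and $t$ with $\Omega=\ext_G(Y,v,t)$ such that either
\begin{enumerate}
\item[(i)] $Y\in\Delta(G)$, or
\item[(ii)] $Y\in\Pi(G)$ and $\cc_G(Y,a)\subsetneq\cc_G(\Omega,a)$.
\end{enumerate}
\end{thm}

\begin{proof}
Assume first that $a\in\Omega$. The vertices of $\Omega\setminus\{a\}$ are pairwise $\Omega$-linked, by paths that avoid $a$. By Proposition \ref{prop:BT}, the set $\Omega\setminus\{a\}$ must then have a full component $K$ in $G\setminus\{a\}$. This is a component of $G\setminus\Omega$, and it does not dominate $\Omega$, so $N_G(K)=\Omega\setminus\{a\}$. Take $Y:=N_G(K)$, $t:=a$ and any $v\in K$. By Lemma \ref{lem:recover}, $Y\in\Delta(G)$ and $\ext_G(Y,v,t)=\Omega$.

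Assume now that $a\notin\Omega$, and let $K:=\cc_G(\Omega,a)$. No connected set of $G$ dominates $\Omega$, so $\Omega$ has no full component in $G\setminus\{a\}$. By Proposition \ref{prop:BT}, some two vertices of $\Omega$ are not $\Omega$-linked in $G\setminus\{a\}$. As $a\in K$, they are partners. Take $v$ and $Y$ from Lemma \ref{lem:key} and any $t\in\Omega\setminus N(K)$, and apply Lemma \ref{lem:recover}.
\end{proof}

From now on $G$ is the input graph. We order its vertices as $a_1,\ldots,a_n$ so that each set $V_i:=\{a_1,\ldots,a_i\}$ is connected, and we put $G_i:=G[V_i]$. Theorem \ref{thm:gen} already answers the question on the total time, if one is willing to store the solutions.

\begin{cor}\label{cor:total}
The set $\Pi(G)$ can be computed in time $O\bigl(n^4m(|\Pi(G)|+|\Delta(G)|)\bigr)$, and hence in time $O(n^5m|\Pi(G)|)$.
\end{cor}

\begin{proof}
We have $\Pi(G_1)=\{\{a_1\}\}$. For $i\geq 2$, start a list with the elements of $\Pi(G_i)$ obtained from $\Pi(G_{i-1})$ by Lemma \ref{lem:lift}. Add the elements of $\Delta(G_i)$, which can be generated in time $O(n^3)$ each \cite{BBC00}. For each set $Y$ in the list and all $v,t\in V_i$, append $\ext_{G_i}(Y,v,t)$ if it belongs to $\Pi(G_i)$ and is not yet present, which is checked in a trie. By Theorem \ref{thm:gen} and induction on $|\cc_{G_i}(\Omega,a_i)|$, each $\Omega\in\Pi(G_i)$ enters the list. One set $Y$ costs time $O(n^3m)$, and the list has at most $|\Pi(G)|+|\Delta(G)|$ elements by Lemmas \ref{lem:lift} and \ref{lem:liftsep}. The second bound follows from $|\Delta(G)|\leq n|\Pi(G)|$ (see \cite{BT02}, or Lemma \ref{lem:phi} below).
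\end{proof}

\section{\pmc\ with Polynomial Delay}\label{sec:delay}

We now turn Theorem \ref{thm:gen} into a reverse search in the sense of Avis and Fukuda \cite{AF96}. The procedure of Corollary \ref{cor:total} visits sets that are not solutions, namely the minimal separators and the potential maximal cliques of the graphs $G_i$ with $i<n$. To bound the delay, we represent each of them by an element of $\Pi(G)$. All free choices in our constructions are resolved by the order $a_1,\ldots,a_n$, so that each construction defines a function of its input.

The \emph{level} of $\Omega\in\Pi(G)$ is the least $i\geq 1$ such that $\Omega\cap V_j\in\Pi(G_j)$ for all $j$ with $i\leq j\leq n$. By Lemma \ref{lem:lift}, for each $Q\in\Pi(G_i)$ there is exactly one $\Omega\in\Pi(G)$ of level at most $i$ with $\Omega\cap V_i=Q$. We denote it by $\lambda_i(Q)$. It can be computed in time $O(nm)$. The only element of level $1$ is $\Omega_0:=\lambda_1(\{a_1\})$, which will be the root of our tree. Minimal separators are represented through their blocks.

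\begin{lem}\label{lem:phi}
Given a block $F$ of $G$, one can compute in time $O(nm)$ a set $\varphi(F)\in\Pi(G)$ such that $F$ is a component of $G\setminus\varphi(F)$.
\end{lem}

\begin{proof}
Let $S:=N(F)$. Start from $G[F\cup S]$ and add the other vertices of $G$ one at a time. The set $F$ is a full component of $S$ throughout. It is the only one at the start, and there is another one at the end. Let $b$ be the first vertex whose addition creates a second full component, and let $H$ be the graph just after this addition. The new full component contains $b$.

We claim that $Q:=S\cup\{b\}$ belongs to $\Pi(H)$. The vertices of $S$ are pairwise $Q$-linked through $F$, and $b$ is $Q$-linked to each of them through the new full component. Among the components of $H\setminus Q$ only $F$ dominates $S$, and $b\notin N(F)$. So $Q$ has no full component, and the claim follows.

Now add the remaining vertices, applying Lemma \ref{lem:lift} at each step. We obtain an element of $\Pi(G)$ that contains $N(F)$ and is disjoint from $F$. Each addition costs time $O(m)$.
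\end{proof}

We also put $\varphi(\emptyset):=\Omega_0$. For a connected set $Z$ and a vertex $t\notin N[Z]$, let $D:=\cc(N[Z],t)$ and observe that $N(D)\subseteq N(Z)$. We let $\cl(Z,t)$ be the component of $G\setminus N(D)$ that contains $Z$. It is a block, since $D$ and $\cl(Z,t)$ are distinct full components of $N(D)$. The next lemma is a form of the usual rule for generating minimal separators \cite{KK98,BBC00}.

\begin{lem}\label{lem:block}
Given a block $F$ of $G$, one can compute in time $O(nm)$ a set $F^-\subsetneq F$, which is empty or a block, and two vertices $v$ and $t$ such that $\cl(F^-\cup\{v\},t)$ is defined and equal to $F$.
\end{lem}

\begin{proof}
Let $B\neq F$ be a full component of $N(F)$ and let $t\in B$. Let $Z\subseteq F$ be connected. Then $B$ is disjoint from $N[Z]$, so $D:=\cc(N[Z],t)$ contains $B$, and $N(F)=N(B)\subseteq N[D]$. The set $\cl(Z,t)$ is connected, contains $Z$ and is disjoint from $N[D]$. Hence $Z\subseteq\cl(Z,t)\subseteq F$.

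Put $F_0:=\emptyset$. As long as $F_j\neq F$, choose $v_j\in F\setminus F_j$ such that $F_j\cup\{v_j\}$ is connected, and put $F_{j+1}:=\cl(F_j\cup\{v_j\},t)$. These sets increase strictly inside $F$, so $F_{j+1}=F$ for some $j<n$. We take $F^-:=F_j$ and $v:=v_j$.
\end{proof}

We call $\Omega\in\Pi(G)\setminus\{\Omega_0\}$ \emph{basic} if $\Omega=\varphi(F)$ for some block $F$. We give each solution a rank, which is a pair of integers, and we compare ranks lexicographically.

\begin{defn}\label{defn:parent}
We put $\rank(\Omega_0):=(0,0)$. Let $\Omega\in\Pi(G)\setminus\{\Omega_0\}$.
\begin{enumerate}
\item[(1)] If $\Omega$ is basic, let $F$ be a block of minimum size with $\varphi(F)=\Omega$. We put $\rank(\Omega):=(1,|F|)$ and $\parent(\Omega):=\varphi(F^-)$.
\item[(2)] Otherwise, let $i\geq 2$ be the level of $\Omega$. We put
\[
\rank(\Omega):=\bigl(i,\,|\cc_{G_i}(\Omega\cap V_i,a_i)|\bigr).
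\]
Let $Y$ be the set given by Theorem \ref{thm:gen} for $G_i$, $a_i$ and $\Omega\cap V_i$.
\begin{enumerate}
\item[(2a)] If $Y\in\Delta(G_i)$, let $S\in\Delta(G)$ be the set with $S\cap V_i=Y$ given by Lemma \ref{lem:liftsep}, and let $F$ be a full component of $S$. We put $\parent(\Omega):=\varphi(F)$.
\item[(2b)] If $Y\in\Pi(G_i)$, we put $\parent(\Omega):=\lambda_i(Y)$.
\end{enumerate}
\end{enumerate}
\end{defn}

Theorem \ref{thm:gen} does apply in (2), since $\Omega\cap V_{i-1}\notin\Pi(G_{i-1})$ by the definition of the level. Cases (2a) and (2b) exclude each other, since a minimal separator has a full component.

\begin{lem}\label{lem:parent}
Let $\Omega\in\Pi(G)\setminus\{\Omega_0\}$. Then $\rank(\parent(\Omega))<\rank(\Omega)$, and $\parent(\Omega)$ can be computed in time $O(n^2m)$.
\end{lem}

\begin{proof}
If $F$ is empty or a block, then $\varphi(F)$ is $\Omega_0$ or is basic, and its rank is at most $(1,|F|)$. This proves the inequality in case (1), where $|F^-|<|F|$, and in case (2a), where $i\geq 2$. In case (2b), the set $P:=\lambda_i(Y)$ has level at most $i$. If $P$ is $\Omega_0$, is basic, or has level less than $i$, then the first coordinate of its rank is less than $i$. Otherwise $\rank(P)=(i,|\cc_{G_i}(Y,a_i)|)$, because $P\cap V_i=Y$. This is less than $\rank(\Omega)$ by Theorem \ref{thm:gen}(ii).

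A block $F$ with $\varphi(F)=\Omega$ is a component of $G\setminus\Omega$ (Lemma \ref{lem:phi}), and all these components are blocks (Lemma \ref{lem:recover}). So at most $n$ evaluations of $\varphi$ decide whether $\Omega$ is basic, and give the block of case (1) if it is. The level is found by at most $n$ tests of cost $O(nm)$. All remaining steps take time $O(nm)$.
\end{proof}

We next show that the children of a solution can be found in a short list.

\begin{defn}\label{defn:cand}
The \emph{candidates} of $P\in\Pi(G)$ are the following elements of $\Pi(G)$:
\begin{enumerate}
\item[(1)] the sets $\varphi(\cl(F\cup\{v\},t))$, where $F$ is empty or a component of $G\setminus P$, and $v,t\in V(G)$ are such that $F\cup\{v\}$ is connected and $t\notin N[F\cup\{v\}]$;
\item[(2)] the sets $\lambda_i(\ext_{G_i}(W\cap V_i,v,t))$, where $W$ is $P$ or the neighbourhood of a component of $G\setminus P$, $2\leq i\leq n$, and $v,t\in V_i$ are such that $\ext_{G_i}(W\cap V_i,v,t)\in\Pi(G_i)$.
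\end{enumerate}
\end{defn}

\begin{lem}\label{lem:cand}
Each $\Omega\in\Pi(G)\setminus\{\Omega_0\}$ is a candidate of $\parent(\Omega)$.
\end{lem}

\begin{proof}
Let $P:=\parent(\Omega)$. We use the notation of Definition \ref{defn:parent}. In case (1), the set $F^-$ is empty or, by Lemma \ref{lem:phi}, a component of $G\setminus P$. By Lemma \ref{lem:block}, $\Omega=\varphi(\cl(F^-\cup\{v\},t))$ for some $v$ and $t$.

In case (2) we have $\Omega=\lambda_i(\Omega\cap V_i)$, and Theorem \ref{thm:gen} gives $v,t\in V_i$ with $\Omega\cap V_i=\ext_{G_i}(Y,v,t)$. It remains to write $Y$ as $W\cap V_i$. In case (2a), $F$ is a component of $G\setminus P$ and we take $W:=N(F)=S$. In case (2b) we take $W:=P$.
\end{proof}

Algorithm \ref{algo:pmc}, called $ListPMC$, walks through the tree defined by the function $\parent$. It keeps the current solution $P$, its depth $d$, and the child $L$ of $P$ that was visited last. Subsets of $V(G)$ are compared by the lexicographic order $\prec$ of their characteristic vectors, and the symbol $\bot$ precedes all of them. Following Uno \cite{Uno03}, we output a solution on entering its subtree if its depth is even, and on leaving its subtree if its depth is odd.

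\begin{algorithm2e}[ht]
\DontPrintSemicolon
\caption{$ListPMC(G)$}\label{algo:pmc}
\SetKw{aoutput}{output}
\SetKw{astop}{stop}
\KwIn{A connected graph $G$ with its vertex order $a_1,\ldots,a_n$.}
\Begin{
$P:=\Omega_0$;\quad $L:=\bot$;\quad $d:=0$;\quad \aoutput $P$\;
\While{true}{
\nl Let $\Omega$ be the $\prec$-least candidate of $P$ such that $\Omega\neq\Omega_0$, $L\prec\Omega$ and $\parent(\Omega)=P$\;
\eIf{$\Omega$ exists}{
\nl $P:=\Omega$;\quad $L:=\bot$;\quad $d:=d+1$\;
\nl \lIf{$d$ is even}{\aoutput $P$}
}{
\nl \lIf{$d$ is odd}{\aoutput $P$}
\nl \lIf{$d=0$}{\astop}
\nl $L:=P$;\quad $P:=\parent(P)$;\quad $d:=d-1$\;
}
}
}
\end{algorithm2e}

\begin{thm}\label{thm:main}
For a connected graph $G$ with $n\geq 2$ vertices and $m$ edges, $ListPMC(G)$ outputs each element of $\Pi(G)$ exactly once. Its delay is $O(n^6m)$ and it works in space $O(n+m)$.
\end{thm}

\begin{proof}
We begin with correctness. By Lemma \ref{lem:parent}, the rank decreases strictly from a solution to its parent. Since $\Omega_0$ is the only solution without a parent, the function $\parent$ defines a tree on $\Pi(G)$ rooted at $\Omega_0$. By Lemma \ref{lem:cand}, all children of $P$ are candidates of $P$. So Line 1 finds the first child of $P$ after $L$, if there is one, and the algorithm performs a depth-first traversal of the tree. The subtree of each node is entered once and left once. The node is output at exactly one of these two moments, according to the parity of its depth.

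Let us bound the delay. Definition \ref{defn:cand} involves $O(n^3)$ triples $(F,v,t)$ and $O(n^4)$ tuples $(W,i,v,t)$. For each of them, the conditions are checked and the candidate is computed in time $O(nm)$, and its parent is computed in time $O(n^2m)$ by Lemma \ref{lem:parent}. One iteration of the loop therefore takes time $O(n^6m)$. An iteration that starts with $d$ odd produces an output, in Line 3 or in Line 4. Each iteration except the last changes the parity of $d$. Hence at most two iterations separate an output from the next one, or from the end. The first output is made after time $O(nm)$.

As for the space, Line 1 examines the candidates one after the other and keeps only the best one so far. There is no recursion, and each construction that we use needs, besides $G$, only a constant number of arrays of size $O(n+m)$.
\end{proof}

\begin{cor}\label{cor:main}
The \pmc\ problem can be solved with polynomial delay and linear space in the class of all graphs.
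\end{cor}

\begin{proof}
Output each isolated vertex as a singleton, and apply Theorem \ref{thm:main} to each of the other components.
\end{proof}

We have not tried to optimise the degree of the polynomial. Note also that the parent of a solution may be larger than the solution itself, so our tree cannot simply be pruned to list the potential maximal cliques of size at most $k$. We do not know whether Proposition \ref{prop:sandwich} can help to lower the dependence on $k$ in \cite{Kenig26} to a single exponential.

\section{Treewidth and Related Problems}\label{sec:appl}

We return to the problems that motivated potential maximal cliques. Their dynamic programming stage is summarised by the following known results.

\begin{prop}[\cite{BT01,FKTV08,FV10}]\label{prop:dp}
Given a graph $G$ on $n$ vertices together with $\Pi(G)$, one can compute the treewidth and the minimum fill-in of $G$ in time $|\Pi(G)|\,n^{O(1)}$. For each fixed $k$, the same holds for a largest induced subgraph of $G$ of treewidth at most $k$.
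\end{prop}

By Corollary \ref{cor:main}, the set $\Pi(G)$ no longer has to be supplied.

\begin{cor}\label{cor:tw}
The treewidth and the minimum fill-in of a graph $G$ on $n$ vertices can be computed in time $|\Pi(G)|\,n^{O(1)}$. For each fixed $k$, so can a largest induced subgraph of treewidth at most $k$.
\end{cor}

The cases $k=0$ and $k=1$ give a maximum independent set and a minimum feedback vertex set. For treewidth, the bound was known in planar graphs \cite{GKTZ25}. Unlike the enumeration, the dynamic programming may need exponential space.

The gain over the bound $|\Delta(G)|^2n^{O(1)}$ of \cite{BT02} can be exponential. Let $G$ consist of two cliques of size $p\geq 2$ joined by a perfect matching. Its minimal separators are the sets, other than the two cliques, that contain exactly one end of each matching edge. Its potential maximal cliques are the sets that contain both ends of one matching edge and exactly one end of each of the others. So $|\Delta(G)|=2^p-2$ and $|\Pi(G)|=p\,2^{p-1}$, and up to polynomial factors the bound drops from $4^p$ to $2^p$.

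\end{document}
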